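\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\x}{\mathbf x}
\newcommand{\n}{\mathbf n}
\newcommand{\half}{\tfrac12}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The fourth moment of Eisenstein series with a power saving}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the regularized fourth moment of the Eisenstein series $E(z,\frac12+iT)$, including its lower order terms, with an error $O(T^{-1/3+\epsilon})$. We also evaluate the fourth moment against an arbitrary smooth test function, with an error $O(T^{-1/6+\epsilon})$. Both errors become $O(T^{-1/2+\epsilon})$ on average over $T$, and for every $T$ under the Lindel\"of Hypothesis.
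\end{abstract}

\maketitle

\section{Introduction}

A basic question about automorphic forms of large eigenvalue is how their values are distributed. Let $X=\Gamma\backslash\mathbb H$, where $\Gamma=PSL_2(\mathbb Z)$, and let $d\mu=y^{-2}dx\,dy$. Hejhal and Rackner \cite{HR} extended the Random Wave Conjecture (RWC) to the Eisenstein series. For the fourth moment on a nice compact set $\Omega\subset X$, it reads
\begin{equation}\label{rwc}
\int_\Omega|E(z,\half+iT)|^4d\mu\sim 3\,\mathrm{vol}(\Omega)\Big(\frac6\pi\log T\Big)^2 .
\end{equation}
Over all of $X$ the integral diverges. Spinu \cite{Sp} and Humphries \cite{Hu} bounded the fourth moment of the truncated Eisenstein series. Djankovi\'c and Khan \cite{DK1} used Zagier's regularization \cite{Za} instead, and proved that
\begin{equation}\label{dk}
\int_X^{reg}|E(z,\half+iT)|^4d\mu=\frac{24}\pi\log^2T+\mathcal M(T)+O(\log^{5/3+\epsilon}T).
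\end{equation}
Here, with $u_j$ the Hecke--Maass cusp forms and $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$,
\[
\mathcal M(T)=\sum_{j\ge1}\frac{\cosh(\pi t_j)}2\,
\frac{|\Lambda(\frac12+2iT,u_j)|^2\Lambda^2(\frac12,u_j)}{L(1,\mathrm{sym}^2u_j)\,|\xi(1+2iT)|^4}.
\]
They conjectured that \eqref{dk} is asymptotic to $\frac{72}\pi\log^2T$. They proved this in \cite{DK2}, with the same error term, and obtained the leading term of the truncated moment in \cite{DK3}. For Hecke--Maass cusp forms, a recent preprint of Zhu \cite{Zh} gives the Gaussian fourth moment against bounded continuous weights, with an error $o(1)$.

The error in \eqref{dk} saves less than one logarithm. Our first aim is to save a power of $T$. Put
\[
\alpha_j=\frac{\xi^{(j)}}{\xi}(1+2iT),\qquad \beta_j=\frac{\xi^{(j)}}\xi(2),\qquad \xi(1+\eta)=\frac1\eta+a_0+a_1\eta+\cdots,
\]
and
\[
\mathcal R(T)=\frac{24}\pi\Big[\Re\alpha_2+2|\alpha_1|^2+\Re(\alpha_1^2)+4(a_0-\beta_1)\Re\alpha_1+2\beta_1^2-\beta_2-2a_0\beta_1+a_0^2\Big].
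\]
This expression occurs in \cite[Proposition 4.2]{DK1}, where it is the source of the term $\frac{24}\pi\log^2T$ in \eqref{dk}.

\begin{thm}[Regularized fourth moment with a power saving]\label{global}
For any $\epsilon>0$, as $T\to\infty$,
\begin{equation}\label{e-global}
\int_X^{reg}|E(z,\half+iT)|^4d\mu=3\mathcal R(T)+O(T^{-1/3+\epsilon}).
\end{equation}
Moreover $\mathcal M(T)=2\mathcal R(T)+O(T^{-1/3+\epsilon})$.
\end{thm}

Our second aim is the local problem \eqref{rwc}, which \cite{DK2,DK3} leave open. Let $\varphi(s)=\xi(2s-1)/\xi(2s)$, let $E^*(z)$ be the constant coefficient in the Laurent expansion of $E(z,w)$ at $w=1$, and put
\[
\cE_T(z)=2E^*(z)-\frac3\pi\frac{\varphi'}\varphi(\half+iT).
\]
This is the density of the main term in the second moment (compare \cite{LS,Yo}). On compact sets it equals $\frac6\pi\log T+O(\log^{2/3+\epsilon}T)$.

\begin{thm}[Local fourth moment with a power saving]\label{local}
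Let $\psi$ be a smooth function on $X$ which decays rapidly at the cusp, together with its derivatives. Then
\begin{equation}\label{e-local}
\int_X\psi(z)|E(z,\half+iT)|^4d\mu=\int_X\psi(z)\big(3\cE_T(z)^2-6E(z,2)\big)d\mu+O_\psi(T^{-1/6+\epsilon}).
\end{equation}
In particular, \eqref{rwc} holds for every compact $\Omega$ of positive volume whose boundary has measure zero.
\end{thm}

\noindent Thus the Gaussian prediction $3\cE_T^2$ needs a correction, the fourth cumulant $-6E(z,2)$. Both theorems follow from one estimate for
\[
H_T(z)=|E(z,\half+iT)|^4-6\cE_T(z)|E(z,\half+iT)|^2+3\cE_T(z)^2+6E(z,2).
\]
Call a smooth function $\psi$ on $X$, possibly depending on $T$, \emph{admissible} if it vanishes above height $2T^2$ and its derivatives of each order (in the hyperbolic metric) are bounded independently of $T$.

\begin{thm}[The fourth cumulant]\label{wick}
For admissible $\psi$ we have
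\begin{equation}\label{e-wick}
\int_X\psi H_T\,d\mu=O(T^{-1/3+\epsilon}).
\end{equation}
\end{thm}

One would like an error $O(T^{-1/2+\epsilon})$ throughout. We obtain this only conditionally or on average.

\begin{thm}[Square root saving]\label{avg}
The absolute values of the error terms in \eqref{e-global}, \eqref{e-local} and \eqref{e-wick} have mean $O(T_0^{-1/2+\epsilon})$ over $T_0\le T\le2T_0$. Under the Lindel\"of Hypothesis for $\zeta$ and the level one $GL_2$ $L$-functions, they are $O(T^{-1/2+\epsilon})$ for every $T$.
\end{thm}

\noindent The exponent $1/6$ is that of the Weyl bound. As explained at the end of the paper, improving it would give a sub-Weyl bound for $GL_2$ $L$-functions.

We do not estimate $\mathcal M(T)$ directly. Four unit vectors in the plane with sum zero form two opposite pairs, and there are three ways to pair them. This observation underlies Zygmund's theorem on the torus \cite{Zy}, and it is exploited through Fourier expansions in \cite{Ki,Zh}. We turn it into an exact partition of unity in the cross ratio of four boundary points. The fourth moment then becomes three times a quadratic form in the Patterson--Sullivan distribution \cite{AZ} of the Eisenstein series. Only spectral parameters up to $T^{1/2+\epsilon}$ contribute to this form, whereas $\mathcal M(T)$ extends to $2T$. Related shortenings by spectral reciprocity and crossing symmetry appear in \cite{HK,Ad}.

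The arithmetic input is a bound for the fourth moment of $L(\frac12+iT,\sigma)$ over spectral parameters up to $T^{2/3}$. It is a companion to the theorem of Jutila and Motohashi \cite{JM}, which concerns parameters beyond $T^{2/3}$. We prove it in Section \ref{s-moment} by the period method of \cite{BR,MV}, with test vectors modelled on those of \cite{BJN}.

\section{Eisenstein series}

Throughout, $T$ is large, $s=\frac12+iT$, and $\epsilon>0$ is arbitrarily small and may change between occurrences. \emph{Negligible} means $O(T^{-A})$ for as large a fixed $A$ as we please. Let $G=PSL_2(\R)$ and $K=PSO(2)$, and put
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \bar n(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\]
We give $K$ total mass $\pi$, and write $dg=d\mu\,dk$ and $d^\times y=dy/|y|$. The height of $g$ is $\mathrm{ht}(g)=\max_{\gamma\in\Gamma}\Im(\gamma gi)$.

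Let $V_w$ be the space of smooth even functions on $\R^2\setminus\{0\}$ which are homogeneous of degree $-2w$, with the action $gf(\x)=f(\x g)$. We identify $f$ with the function $f(k)=f((0,1)k)$ on $K$, and let $\|f\|$ be its $L^2(K)$-norm. Put
\[
\hat f(y)=\int_\R f(1,b)e(-by)\,db,\qquad W_f(y)=|y|^{1-w}\hat f(y),
\]
defined by continuation from $\Re w>\frac12$. For $\Re w=\frac12$ the action is unitary and $\|f\|^2=\int|\hat f|^2dy=\int|W_f|^2d^\times y$.

The series
\[
Z_w(f)(g)=\frac12\sum_{\x\in\mathbb Z^2\setminus\{0\}}f(\x g)
\]
continues meromorphically, with at most a simple pole at $w=1$. By Poisson summation,
\begin{multline}\label{fourier}
Z_w(f)(n(x)a(y))=\zeta(2w)f(0,1)y^w+\zeta(2w-1)\hat f(0)y^{1-w}\\
+\sum_{n\ne0}\frac{\tau_{w-1/2}(|n|)}{|n|^{1/2}}W_f(ny)e(nx),
\end{multline}
where $\tau_\alpha(n)=\sum_{ab=n}(a/b)^\alpha$. We call $E(f,w)=Z_w(f)/\zeta(2w)$ the Eisenstein series of exponent $w$ attached to $f$. For $f=1$ on $K$ it is $E(z,w)$.

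In a vertical strip, away from the pole, $Z_w(f)(g)$ is bounded by a fixed power of $(1+|w|)\mathrm{ht}(g)$ times a fixed $C^j$-norm of $f$. Hence tensor products of the $Z_w$ extend, by Fourier series on $K$, to smooth multi-homogeneous functions. Also, a test function which is negligible in every $C^j$-norm may be discarded at heights $T^{O(1)}$. We shall use this without comment.

\section{Regularized integrals and the Plancherel formula}

\subsection{The spectrum}
Let $\sigma$ run over the representations of $G$ generated by Hecke--Maass cusp forms of spectral parameter $t$, by holomorphic Hecke cusp forms of weight $2m\ge12$ together with their conjugates, and by the series $Z_{1/2+it}(f)$. Put $C_\sigma=1+|t|$ and $\lambda_\sigma=\frac14+t^2$, or $C_\sigma=m$ and $\lambda_\sigma=m(1-m)$ in the holomorphic case. We recall some standard facts (see \cite{BH,MV}).

A smooth vector $v\in\sigma$ has nonzero Fourier modes $\lambda_\sigma(|n|)|n|^{-1/2}W_v(ny)e(nx)$ at $n(x)a(y)$, where $L(w,\sigma)=\sum\lambda_\sigma(n)n^{-w}$. The norm $\|v\|^2=\int_{\R^\times}|W_v|^2d^\times y$ is invariant, and every function in $C_c^\infty(\R^\times)$ occurs as a $W_v$. The generator of $\bar n(x)$ acts on $W_v$ by
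\begin{equation}\label{lower}
\frac i{2\pi}\Big(y\frac{d^2}{dy^2}+\frac{\lambda_\sigma}y\Big).
\end{equation}
Since $\sigma$ is tempered, there is a fixed Sobolev norm $\mathcal S$ such that
\begin{equation}\label{sob}
W_v(y)\ll\mathcal S(v)\min(|y|^{1/3},|y|^{-1}).
\end{equation}
If $\sigma$ is Eisenstein or comes from an even Maass form, it is isomorphic to $V_{1/2+it}$ by a map preserving $W$. For odd Maass forms, $L(\frac12,\sigma)=0$.

For a smooth function $\Pi\ll\mathrm{ht}^{1/4}$ of mean zero on $\Gamma\backslash G$,
\begin{equation}\label{planch}
\int|\Pi|^2dg=\int\sum_v\Big|\int\Pi\bar v\,dg\Big|^2d\sigma,
\end{equation}
where $v$ runs over an orthonormal basis of weight vectors. Up to absolute constants, $d\sigma$ gives a cuspidal $\sigma$ the mass $1/L(1,\mathrm{sym}^2\sigma)$, and equals $|\zeta(1+2it)|^{-2}dt$ on the continuous spectrum. The spectral large sieve \cite{DI} gives
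\begin{equation}\label{ls}
\int_{C_\sigma\le U}|L(\half,\sigma)|^4d\sigma\ll U^{2+\epsilon}.
\end{equation}

\subsection{Regularization}
Suppose that, up to rapid decay, a function on $\Gamma\backslash G$ equals a finite sum of terms $c(k)y^\alpha\log^jy$ in the cusp. Its integral over $\mathrm{ht}\le A$ then has an expansion in terms $A^\beta\log^jA$. We let $\int^{reg}$ be the constant term of this expansion, and use the same definition on $X$. When no $\alpha$ equals $1$ this is Zagier's integral \cite{Za}, \cite[Section 4.3]{MV}. It vanishes on an Eisenstein series of exponent $w\neq0,1$, and on a product of two with exponents $w\ne w',1-w'$. Against an Eisenstein series it is computed by unfolding and dropping the pure powers of $y$.

Unfolding $Z_{w_1}$ and using \eqref{fourier}, we get for $\Re w_1,\Re w_2$ near $\frac12$
\begin{equation}\label{rs}
\int^{reg}Z_{w_1}(f_1)Z_{w_2}(f_2)\bar v\,dg=L(w_1+w_2-\half,\sigma)L(\half+w_1-w_2,\sigma)\,\cL(f_1\otimes f_2,v),
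\end{equation}
where
\begin{equation}\label{L1}
\cL(f_1\otimes f_2,v)=\int_Kf_1((0,1)k)\int_{\R^\times}W_{kf_2}(y)\overline{W_{kv}(y)}\,|y|^{w_1-1}d^\times y\,dk .
\end{equation}
This form is $G$-invariant, and one may replace $k,dk$ by $\bar n(x),dx$. If $w_1-w_2=i\tau$ with $\tau$ real, opening the Fourier transform gives
\begin{equation}\label{L2}
\cL(\Phi,v)=\int_K\int_\R\Phi((0,1)k,(1,b)k)\,\overline{P_\tau(n(b)kv)}\,db\,dk,
\end{equation}
where $P_\tau(v)=\int W_v(y)|y|^{-i\tau}d^\times y$. (This holds first for $\Re w_2>\frac12$, and then by continuation.) If the two arguments of $\Phi$ are proportional to $(1,b_1)$ and $(1,b_2)$, then $db\,dk=(b_1-b_2)^{-2}db_1db_2$. We write
\[
h_\sigma(\Phi)=\sum_v|\cL(\Phi,v)|^2.
\]
Suppose that each Lie derivative of $\Phi$ costs a factor $O(U)$. Applying the Casimir operator and the generator of $K$ repeatedly, we see that the $\sigma$ with $C_\sigma>UT^\epsilon$, and the weights exceeding $UT^\epsilon$, contribute negligibly.

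For four series $Z_j=Z_{s_j}(f_j)$, put
\[
\mathcal P_{12|34}=\int\sum_v\Big(\int^{reg}Z_1Z_2\bar v\,dg\Big)\Big(\int^{reg}Z_3Z_4v\,dg\Big)d\sigma .
\]
The deformation argument below is that of \cite[Section 5]{MV}.

\begin{lem}\label{recip}
Let $s_j\in\{\frac12,s,\bar s\}$. Suppose that $\|f_j\|\ll1$ and that each $C^n$-norm of $f_j$ is $T^{O_n(1)}$. Then $\mathcal P_{12|34}=\mathcal P_{13|24}+O(T^\epsilon)$.
\end{lem}

\begin{proof}
Replace $s_j$ by $w_j=s_j+2^j\eta$, keeping $f_j$ fixed on $K$. By \eqref{rs}, both sums are holomorphic for $|\eta|\le1/\log T$. So it suffices to bound their difference for $|\eta|=1/\log T$.

The constant term of $Z_j$ is $\zeta(2w_j)f_j(k)y^{w_j}+\zeta(2-2w_j)f_j^*(k)y^{1-w_j}$. Here $f\mapsto f^*$ multiplies weight $2n$ by $\pm\pi^{2w-1}\Gamma(1-w+|n|)/\Gamma(w+|n|)$, so $\|f_j^*\|\ll1$. Thus $Z_1Z_2$ has four terms in the cusp, with exponents $w=1\pm(w_1-\frac12)\pm(w_2-\frac12)$. Let $E_{12}$ be the sum of the four corresponding Eisenstein series. Then $Z_1Z_2-E_{12}$ has mean zero, and \eqref{planch} gives the regularized Plancherel formula (compare \cite[Proposition 3.1]{DK1})
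\[
\int^{reg}Z_1Z_2Z_3Z_4=\mathcal P_{12|34}+\int^{reg}E_{12}Z_3Z_4+\int^{reg}Z_1Z_2E_{34}.
\]
The left side is symmetric, so it is enough to bound the last two integrals. After unfolding, a typical term is
\begin{multline*}
\zeta(2w_1)\zeta(2w_2)\frac{\prod_{\pm,\pm}\zeta(w\pm(w_3-\frac12)\pm(w_4-\frac12))}{\zeta(2w)}\\
\times\int_Kf_1(k)f_2(k)\int W_{kf_3}(y)W_{kf_4}(-y)|y|^{w-1}d^\times y\,dk .
\end{multline*}
No signed sum of distinct powers of $2$ vanishes. So each argument of $\zeta$ in the numerator is at distance $\gg1/\log T$ from $1$, with real part $1+O(1/\log T)$. The zeta factors are therefore $O(T^\epsilon)$.

The inner integral is at most $\int|\widehat{kf_3}(y)\widehat{kf_4}(-y)||y|^{O(1/\log T)}dy$. The function $kf_j(1,\cdot)$ has $L^2$-norm $O(1)$, and its $L^{4/3}$-norm and $H^1$-norm are $T^{O(1)}$. The last two bounds dispose of the range $|\log|y||>A\log T$ for large $A$, and the rest is $O(1)$ by Cauchy--Schwarz. Cauchy--Schwarz on $K$ finishes the proof.
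\end{proof}

\section{A fourth moment of $L$-functions}\label{s-moment}

\begin{prop}\label{moment}
We have
\[
S(T):=\int_{C_\sigma\le T^{2/3}}|L(\half+iT,\sigma)|^4d\sigma\ll T^{4/3+\epsilon}.
\]
\end{prop}

We shall bound $S(T)$ in terms of $S(2T)^{1/4}$. The following local estimate is needed.

\begin{lem}\label{upper}
Let $f\in V_{1/2+i\tau/2}$ with $\tau$ real and $\|f\|\ll1$. Suppose that $\hat f$ is supported in $[Y,Y+Y/N]$, where $Y>0$ and $2\le N\le T$.

(i) If $\sigma\simeq V_{1/2+it}$ is Eisenstein or even, and $C_\sigma\le T$, then $h_\sigma(f\otimes\bar f)\ll T^\epsilon(NC_\sigma)^{-1}$.

(ii) If $\sigma$ is holomorphic of weight $2m$, then $h_\sigma(f\otimes\bar f)\ll1$. If also $\tau=0$, then $h_\sigma(f\otimes\bar f)\ll N^{-2m}$.
\end{lem}

\begin{proof}
Write $f(b)$ for $f(1,b)$.

(i) The Fourier transform of $|y|^{-1/2-i\alpha}$ is a unimodular constant times $|b|^{-1/2+i\alpha}$. So, up to such a constant, $P_\tau(v)=\int v(1,b)|b|^{-1/2+it+i\tau}db$. Inserting this in \eqref{L2} gives $h_\sigma(f\otimes\bar f)=\int|\Psi(b)|^2db$, where
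\[
\Psi(b)=\iint f(b_1)\overline{f(b_2)}\,|b_1-b_2|^{-\frac12+it}|b_1-b|^{-\frac12-it+i\tau}|b_2-b|^{-\frac12-it-i\tau}db_1db_2 .
\]
Put $b_2=b+ru$ and $b_1=b+r(1+u)$, and apply Parseval in $r$. We obtain
\[
|\hat\Psi(h)|\le\int|\hat f(y)\hat f(y-h)|\,y^{-1/2}|J(h/y)|\,dy,
\]
where
\[
J(\eta)=\int_\R|u|^{-\frac12-it-i\tau}|1+u|^{-\frac12-it+i\tau}|1+\eta u|^{-\frac12+it}du .
\]
Since $|h|\le Y/N$, it suffices to show that $J(\eta)\ll C_\sigma^{-1/2}\log R$ for $0<|\eta|\le\frac12$, where $R=2T/|\eta|$.

For $|t|\le1$ this is trivial, so let $|t|>1$. The amplitude is $|C(u)|^{-1/2}$ and the phase has derivative $-Q(u)/C(u)$, where
\[
C(u)=u(1+u)(1+\eta u),\qquad Q(u)=t\eta u^2+(2t+\tau\eta)u+t+\tau .
\]
The discriminant of $Q$ is $4t^2(1-\eta)+\tau^2\eta^2\ge t^2$. Hence $|Q(u)|\ge\frac12|t|d(u)$, where $d(u)$ is the distance to the nearer root.

The set where $Q^2\ge|tC|$ splits into $O(1)$ intervals on which $|C|^{1/2}/|Q|$ is monotone and at most $|t|^{-1/2}$. Integrating by parts once, it contributes $O(|t|^{-1/2})$. On the complement, $|C|^{-1/2}\le2|t|^{-1/2}/d(u)$. The part with $d(u)\ge1/R$ and $|u|\le R$ therefore gives $O(|t|^{-1/2}\log R)$. On the remaining part, the integral of $|C|^{-1/2}$ is $O(T^{-1/2})$.

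(ii) The Hermitian form $\int_K\int|W_{kv}(y)|^2y^{-2}dy\,dk$ is $G$-invariant. Testing it on $W_v=y^me^{-4\pi y}$, $y>0$, shows that it equals $4\pi^2\|v\|^2/(2m-1)$. Cauchy--Schwarz in \eqref{L1} gives the first bound.

Let $\tau=0$. By symmetry, assume $W_v$ is supported on $y>0$. Realize $v$ in $V_m$ by $v(1,b)=\int W_v(h)h^me(bh)d^\times h$. Then
\[
P_0(v)=\frac{(2\pi)^m}{i^m\Gamma(m)}\int_0^{\pm\infty}v(1,b)b^{m-1}db
\]
for either sign. With $r=b_1-b_2$, formula \eqref{L2} expresses $\cL(f\otimes\bar f,v)$ as a sum of two terms, equal up to unimodular constants to
\[
\frac{(2\pi)^m}{\Gamma(m)}\int_0^1(u-u^2)^{m-1}\int_{\pm r>0}|r|^{m-1}\int f(b+r)\overline{f(b)\,v(1,b+ur)}\,db\,dr\,du .
\]
The $b$-integral equals $\iint\hat f(y)\overline{\hat f(y-h)W_v(h)}\,h^me(r(y-uh))\,dy\,d^\times h$. The $r$-integral, taken as an Abel limit, has modulus $\Gamma(m)(2\pi(y-uh))^{-m}$, and $y-uh\ge Y$. Thus
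\[
\cL(f\otimes\bar f,v)\ll\int_0^{Y/N}|W_v(h)|(h/Y)^md^\times h\ll N^{-m}\|v\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{moment}]
Fix a small $\epsilon_0>0$, and put
\[
N=T^{2/3},\qquad Y=T^{4/3+\epsilon_0},\qquad N'=\frac{1/4+T^2}{4\pi^2Y}\asymp NT^{-\epsilon_0}.
\]
Fix a nonzero $\phi_0\in C_c^\infty(0,1)$, and $\phi_1$ with $\hat\phi_1\in C_c^\infty(-1,1)$ and $\int\phi_1=1$. Let $W(y)=N^{1/2}\phi_0(N(y/Y-1))$. Define $f_1\in V_{1/2}$ and $f_2\in V_s$ by
\[
f_1(x,1)=e(-N'x)\phi_1(x),\qquad W_{f_2}=W.
\]
Both have norm $\asymp1$. We claim that
\begin{equation}\label{hlow}
h_\sigma(f_1\otimes f_2)\gg Y^{-1}\qquad(C_\sigma\le N).
\end{equation}

Take $v\in\sigma$ with $W_v=W$. Consider the operator \eqref{lower} for $\sigma$, and the operator \eqref{lower} for $V_s$ minus $2\pi iN'$. In the variable $N(y/Y-1)\in[0,1]$, their coefficients are $O(T^{-\epsilon_0})$ together with all derivatives. Indeed, $N^2/Y$, $\lambda_\sigma/Y$ and $T^2/(NY)$ are all $O(T^{-\epsilon_0})$.

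Expand $\bar n(x)v$ and $e(-N'x)\bar n(x)f_2$ by Taylor's formula in $x$, to a large order. The remainders have Sobolev norm $\ll T^{-A}(1+|x|)^{O_A(1)}$, so by \eqref{sob} they contribute negligibly to \eqref{L1}. The other terms are supported where $W$ is, and all but the first are smaller by a factor $T^{-\epsilon_0}$. Hence
\[
\cL(f_1\otimes f_2,v)=\int|W(y)|^2y^{-1/2}d^\times y+O(T^{-\epsilon_0}Y^{-1/2}),
\]
which proves \eqref{hlow}.

Apply Lemma \ref{recip} to $f_1,f_2,\bar f_1,\bar f_2$. By \eqref{rs} and \eqref{hlow},
\[
\frac{S(T)}Y\ll T^\epsilon+\int|L(\half,\sigma)|^3|L(\half+2iT,\sigma)|\,\big(h_\sigma(f_1\otimes\bar f_1)h_\sigma(f_2\otimes\bar f_2)\big)^{1/2}d\sigma .
\]
Each Lie derivative of $f_1$ costs $O(N')$, so we may restrict to $C_\sigma\le N$. Lemma \ref{upper} applies to $f_2$. It also applies to the rotate $(1,b)\mapsto f_1(-b,1)$ of $f_1$, whose Fourier transform is supported in $[N'-1,N'+1]$.

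Odd Maass forms contribute nothing. As $m\ge6$, the holomorphic forms contribute $O(1)$ by convexity. For the rest, H\"older's inequality and \eqref{ls} on dyadic ranges give
\[
\frac{S(T)}Y\ll T^\epsilon+\frac{T^\epsilon}{N'}\max_{1\le U\le N}U^{1/2}S(2T)^{1/4}.
\]
So $S_0(T)=1+T^{-4/3}S(T)$ satisfies $S_0(T)\ll T^\epsilon S_0(2T)^{1/4}$ for every $\epsilon>0$. By convexity, $\vartheta=\limsup\log S_0(T)/\log T$ is finite. We have shown that $\vartheta\le\vartheta/4$, and hence $\vartheta=0$.
\end{proof}

Define
\[
M(U)=1+\int_{C_\sigma\le U}|L(\half,\sigma)L(\half+2iT,\sigma)|^2d\sigma,\qquad
\Delta=T^{-1/2}+\max_{1\le U\le T^{1/2}}\frac{M(UT^\epsilon)}{UT}.
\]
By Cauchy--Schwarz, \eqref{ls} and Proposition \ref{moment},
\begin{equation}\label{M}
M(U)\ll UT^{2/3+\epsilon}\quad(1\le U\le T^{2/3}),\qquad\text{and so}\qquad\Delta\ll T^{-1/3+\epsilon}.
\end{equation}

\section{A distribution on the space of geodesics}

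Let $\cG$ be the space of unoriented geodesics $\ell=\{b_1,b_2\}$ in $\mathbb H$. It carries the invariant measure $d\ell=(b_1-b_2)^{-2}db_1db_2$, $b_1<b_2$, and we fix a Riemannian metric on it. Let $p_z(\ell)$ be the hyperbolic sine of the signed distance from $z$ to $\ell$. The sign will not matter.

Independent vectors $\x=(c,d)$ and $\x'=(c',d')$ determine the geodesic $\ell=\{-d/c,-d'/c'\}$. With $\|\x\|_z^2=|cz+d|^2/y$, we have
\begin{equation}\label{gram}
\|\x\|_z^2\|\x'\|_z^2=\det(\x,\x')^2\big(1+p_z(\ell)^2\big).
\end{equation}
For $F\in C_c^\infty(\cG)$, put $gF(\ell)=F(g^{-1}\ell)$ and $\Phi_F(\x,\x')=|\det(\x,\x')|^{-2s}F(\ell)$. The Patterson--Sullivan distribution is
\[
\nu(F)=\frac{(Z_s\otimes Z_s)(\Phi_F)(1)}{\zeta(2s)\zeta(2s-1)}.
\]
It is $\Gamma$-invariant, and the denominator has modulus $T^{1/2+o(1)}$.

To describe its main term, put
\[
\n(F)=\int_\R F(\{b,\infty\})\,db,\qquad c_T=\frac{\zeta'}\zeta(2s)-\frac{\zeta'}\zeta(2s-1)\ll\log T.
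\]
We have $\n(n(x)a(y)F)=y\,\n(F)$ and $\int_K\n(kF)dk=2\int F\,d\ell$. So
\[
\mathrm{Eis}_z(F,w)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\Im(\gamma z)^{w-1}\n(\gamma F)
\]
is a value of an Eisenstein series of exponent $w$, with residue $\frac6{\pi^2}\int F\,d\ell$ at $w=1$. Let $\mathrm{Eis}^*_z(F)$ be its constant Laurent coefficient there, and define
\begin{equation}\label{nu0}
\nu_0(F)=2\,\mathrm{Eis}^*_z(F)+\frac6{\pi^2}\int F(\ell)\big(2c_T+\log(1+p_z(\ell)^2)\big)d\ell .
\end{equation}
This does not depend on $z$. Indeed, on passing from $z$ to $z'$, the first term changes by twice the residue of the series with the extra factor $\log(\Im\gamma z'/\Im\gamma z)$. Adding the contributions of the two ends of $\ell$ and using \eqref{gram}, this change is
\[
\frac6{\pi^2}\int F\log\frac{1+p_z^2}{1+p_{z'}^2}\,d\ell,
\]
which cancels the change in the second term. In particular $\nu_0$ is $\Gamma$-invariant. Put $\nu_1=\nu-\nu_0$.

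For $T^{-1/2}\le\delta\ll1$, a \emph{$\delta$-bump} is a function on $\cG$ supported in a ball of radius $O(\delta)$ inside a fixed compact set, whose derivatives of each order $j\ge0$ are $O_j((T^\epsilon/\delta)^j)$.

\begin{prop}\label{variance}
For a $\delta$-bump $F$,
\[
\int_{\mathrm{ht}(g)\le T^3}|\nu_1(gF)|^2dg\ll T^{-1+\epsilon}\delta^4M(T^\epsilon/\delta)\ll T^\epsilon\delta^3\Delta,
\]
where the integral is taken in $\Gamma\backslash G$.
\end{prop}

\begin{proof}
\emph{Behaviour in the cusp.} The function $\Phi_F$ vanishes near the diagonal. So the products of the constant terms in \eqref{fourier} contribute
\begin{equation}\label{cusp}
2y\,\n(kF)+y^{2-2s}f(k)
\end{equation}
to $\nu(n(x)a(y)kF)$. Here, by continuation from $\Re s>\frac12$,
\[
f(k)=2\frac{\zeta(2s-1)}{\zeta(2s)}\int_0^\infty r^{1-2s}I_k(r)\,d^\times r,\qquad I_k(r)=\int kF(\{b,b+r\})\,db .
\]
The function $I_k$ vanishes for small $r$ and is smooth in $1/r$, with $(r\partial_r)^jI_k\ll r^{-1}(T^\epsilon/\delta)^j$ for $j\ge1$. Each integration by parts thus saves $T^{1-\epsilon}\delta$. Hence $f$ and its derivatives are negligible, and so is $E(f,2-2s)$ at heights up to $T^3$. It is therefore enough to bound the $L^2$-norm of
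\[
\Pi(g)=\nu_1(gF)-E(f,2-2s)(g).
\]
Taking $z=gi$ in \eqref{nu0}, we see that $\Pi$ grows at most logarithmically.

\emph{The mean of $\Pi$ is zero.} After averaging over $K$, we may suppose that $F$ is an even function of $p=p_i(\ell)$, so that $\int F\,d\ell=\frac\pi2\int F\,dp$. Consider
\[
R(w)=\int_X^{reg}\Pi\,E(z,w)\,d\mu=\int_X^{reg}\nu(gF)E(z,w)\,d\mu .
\]
Take $\Re s$ large for the moment. In the series for $\nu$, write the terms with $c,c'\ge1$ as $c=ea$, $c'=ea'$, with $(a,a')=1$ and $\det(\x,\x')=\pm ej$. Their contribution to the zeroth Fourier coefficient is
\[
\frac{2y}{\zeta(2s)\zeta(2s-1)}\sum_{e,j\ge1}\sum_{(a,a')=1}e\,(ej)^{-2s}I_1\Big(\frac j{eaa'y}\Big),
\]
and the other terms give a pure power of $y$. Integrating against $y^{w-2}dy$, and continuing in $s$ and $w$, we get
\[
R(w)=2\frac{\zeta(2s-w)\zeta(2s+w-1)\zeta(w)^2}{\zeta(2s)\zeta(2s-1)\zeta(2w)}\int F(\ell)|b_1-b_2|^{1-w}d\ell .
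\]
By \eqref{gram}, the $K$-average of $\log|b_1-b_2|$ is $2\log2-\frac12\log(1+p^2)$. Put $c_0=2\gamma_0-2\log2-2\frac{\zeta'}\zeta(2)$, where $\gamma_0$ is Euler's constant. Then $R(1+\eta)=B_2\eta^{-2}+B_1\eta^{-1}+O(1)$, with
\[
B_2=\frac6\pi\int F\,dp,\qquad B_1=\frac6\pi\int F\big(c_0+c_T+\half\log(1+p^2)\big)dp .
\]
On the other hand, $E^*$ has constant term $y+\frac3\pi(c_0-\log y)$. So in the cusp $\Pi$ equals $B_2\log y-B_1$ plus a multiple of $y^{2s-1}$, up to rapid decay. By the definition of the regularized integral, the polar part of $R(1+\eta)$ is then
\[
B_2\eta^{-2}+\Big(B_1+\frac3\pi\int_X\Pi\,d\mu\Big)\eta^{-1}.
\]
Hence $\int_X\Pi\,d\mu=0$.

\emph{The spectral coefficients.} The Eisenstein series and constants subtracted from $\nu(gF)$ are orthogonal to every $\sigma$ in the regularized sense. By \eqref{planch} and \eqref{rs},
\[
\int|\Pi|^2dg\ll T^{-1+\epsilon}\int|L(\half,\sigma)L(\half+2iT,\sigma)|^2h_\sigma(\Phi_F)\,d\sigma .
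\]
We may restrict $C_\sigma$ and the weights to be at most $T^\epsilon/\delta$. For a unit vector $v$ with such weights, \eqref{sob} and Cauchy--Schwarz give $\int|W_{kv}|d^\times y\ll T^\epsilon$. By \eqref{L2}, $\cL(\Phi_F,v)\ll T^\epsilon\int|F|d\ell$. Thus $h_\sigma(\Phi_F)\ll T^\epsilon\delta^4$, as required.
\end{proof}

\section{Proof of Theorem \ref{wick}}

We shall prove the more precise bound
\begin{equation}\label{precise}
\int_X\psi H_T\,d\mu\ll T^\epsilon\Delta ,
\end{equation}
which implies the theorem by \eqref{M}. Write $E=E(z,s)$.

\subsection{The three pairings}
In the hyperboloid model, let $\ell,\ell'$ have unit normal vectors $e,e'$. Then
\[
p=p_z(\ell)=\langle z,e\rangle,\qquad q=p_z(\ell')=\langle z,e'\rangle .
\]
Put $u=\langle e,e'\rangle$. The geodesics cross exactly when $|u|<1$. For $\{0,\infty\}$ and $\{b,b'\}$ we have $|u|=|b+b'|/|b-b'|$. Also
\begin{equation}\label{grad}
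|\nabla p|^2=1+p^2,\qquad|\nabla q|^2=1+q^2,\qquad\nabla p\cdot\nabla q=u+pq .
\end{equation}

Fix a smooth $\omega_0$ with $\omega_0(x)+\omega_0(-x)=1$ and $\omega_0(x)=0$ for $x\ge1$. Define
\[
\omega(\ell,\ell')=\omega_0\Big(T\log\frac{1+|u|}2\Big).
\]
Any four distinct boundary points can be moved by an isometry to $\infty,0,-x,1-x$, with $0<x\le\frac12$. For the three ways of joining them in pairs, $(1+|u|)/2$ takes the values $1-x$, $(1-x)^{-1}$ and $x^{-1}\ge2$. Therefore
\begin{equation}\label{pou}
\sum_{\text{three pairings}}\omega(\ell,\ell')=1 .
\end{equation}

Let $\rho=T^{-1/2+\epsilon}$, and fix an even $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Put
\[
\kappa(s)=\frac{\sqrt\pi\,\Gamma(s-\frac12)}{\Gamma(s)},\qquad D(p)=\kappa(s)^{-1}\chi(p/\rho)(1+p^2)^{-s}.
\]
Then $D^{(j)}\ll T^{1/2}(T^\epsilon/\rho)^j$. Since $\kappa(s)$ is the continuation of $\int(1+p^2)^{-s}dp$, integration by parts shows that, up to negligible errors,
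\[
\int D\,dp=1,\qquad\int D(p)\log(1+p^2)\,dp=-\frac{\kappa'}\kappa(s).
\]
As $\varphi(s)=\kappa(s)\zeta(2s-1)/\zeta(2s)$, we deduce from \eqref{nu0} that
\begin{equation}\label{nu0D}
\nu_0(D(p_z))=\cE_T(z)+O(T^{-A})
\end{equation}
at heights up to $T^3$. For $\Gamma$-invariant distributions $\nu',\nu''$ on $\cG$, define the symmetric form
\[
B(\nu',\nu'')=\int_X\psi(z)\,(\nu'\otimes\nu'')\big(\omega D(p)D(q)\big)\,d\mu(z).
\]

To localize, fix $\psi_0\in C_c^\infty(\mathbb H)$ with $\int\psi_0\,d\mu=1/\pi$, and put $\psi_g(z)=\psi(gz)\psi_0(z)$. For $\Gamma$-invariant $h$,
\begin{equation}\label{loc}
\int_X\psi h\,d\mu=\int_{\Gamma\backslash G}\int_{\mathbb H}\psi_g(z)h(gz)\,d\mu(z)\,dg .
\end{equation}
The $\psi_g$ lie in a bounded subset of $C_c^\infty(\mathbb H)$, and vanish for $\mathrm{ht}(g)>T^3$.

\begin{lem}\label{cross}
For admissible $\psi$ we have, up to negligible errors,
\[
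\int_X\psi|E|^2d\mu=\int_X\psi\,\nu(D(p_z))\,d\mu,\qquad\int_X\psi|E|^4d\mu=3B(\nu,\nu).
\]
\end{lem}

\begin{proof}
We have
\[
|E|^2=\frac{E^2}{\varphi(s)}=\frac{Z_s(\|\cdot\|_z^{-2s})(1)^2}{\kappa(s)\zeta(2s)\zeta(2s-1)}.
\]
The functional $Z_s^{\otimes4}$ is symmetric. By \eqref{gram} and \eqref{loc}, the second claim follows if
\[
\int_{\mathbb H}\psi_g(z)\prod_{j=1}^4\|\x_j\|_z^{-2s}\Big(1-\sum_{\text{pairings}}\omega\,\chi(p/\rho)\chi(q/\rho)\Big)d\mu
\]
is negligible in every $C^j$-norm, as a function of four unit vectors. This function is smooth with polynomially bounded derivatives. By interpolation it suffices to bound its values, and by continuity we may take the four boundary points distinct. By \eqref{pou}, we must show that
\[
\int_{\mathbb H}\psi_g\prod_j\|\x_j\|_z^{-1}\big(1-\chi(p/\rho)\chi(q/\rho)\big)e^{-2iT\phi}d\mu,\qquad\phi=\half\log\big((1+p^2)(1+q^2)\big),
\]
is negligible whenever $|u|\le1+O(1/T)$. On the support of $\psi_g$, the product $\prod\|\x_j\|_z^{-1}$ and $\nabla\phi$ are bounded together with all their derivatives.

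Let $c>0$ be a small constant. By \eqref{grad},
\[
|\nabla\phi|^2=\frac{p^2+q^2+2upq+4p^2q^2}{(1+p^2)(1+q^2)}.
\]
This is $\gg_c1$ where $\max(|p|,|q|)\ge c$, so that region is negligible by integration by parts. Split the rest smoothly into pieces with $\max(|p|,|q|)\asymp R$, where $\rho\ll R\ll c$.

Let $t$ be arclength along $\ell$. In the Fermi coordinates $(t,p)$,
\[
d\mu=dt\,dp,\qquad q=up+\sqrt{1+p^2}\,r(t),\qquad r'(t)^2=r(t)^2+1-u^2 .
\]
Thus $|p|+|r|\asymp R$. As a function of $(p,r)$, the phase $\phi$ equals $\frac12(p^2+(up+r)^2)$ plus terms of order at least four. Split smoothly once more, into two parts.

Where $|r|\le|p|/2$, we have $|\partial_p\phi|\gg R$, and we integrate by parts in $p$. Where $|r|\ge|p|/4$, we have $r'^2\ge r^2-O(1/T)\gg R^2$. So on each of at most two branches, $t$ is a function of $r$ with $d^jt/dr^j\ll R^{-j}$. There we integrate by parts in the coordinates $(p,r)$, in which the gradient of $\phi$ is $\gg R$. In both parts the amplitude varies on the scale $R$, so each step saves $TR^2\gg T^\epsilon$. This proves the second claim.

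The first is proved in the same way. There is only one geodesic, the phase is $\frac12\log(1+p^2)$, and integration by parts in $p$ suffices.
\end{proof}

\subsection{The error term}

\begin{lem}\label{err}
We have $B(\nu_1,\nu_1)\ll T^\epsilon\Delta$.
\end{lem}

\begin{proof}
By \eqref{loc}, $B(\nu_1,\nu_1)=\int_{\Gamma\backslash G}(\nu_1\otimes\nu_1)(g\mathcal K_g)\,dg$, where
\[
\mathcal K_g(\ell,\ell')=\omega(\ell,\ell')\int_{\mathbb H}\psi_gD(p)D(q)\,d\mu .
\]
This kernel is supported in a fixed compact set. We claim that its derivatives of order $j\ge0$ are
\begin{equation}\label{kernel}
\ll T^\epsilon\delta^{-1}(T^\epsilon/\delta)^j\qquad\text{where }\ \rho+\mathrm{dist}(\ell,\ell')\asymp\delta .
\end{equation}
For $\mathrm{dist}(\ell,\ell')\ll\rho$ this follows from trivial estimation. Indeed $|u|-1$ vanishes to second order on the diagonal, so a derivative of $\omega$ costs $O(T\rho)$.

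Now let $\mathrm{dist}(\ell,\ell')\asymp\delta$ exceed a large multiple of $\rho$. Where the integrand is nonzero, both geodesics pass within $O(\rho)$ of $z$. So the lines spanned by $\nabla p$ and $\nabla q$ make an angle $\asymp\delta$. By \eqref{grad}, the Jacobian of $z\mapsto(p,q)$ is
\[
(1-u^2+p^2+q^2-2upq)^{1/2}\asymp\delta .
\]
Hence $1-u^2\asymp\delta^2$. It follows that $\omega=1$ and that the geodesics cross, so $z\mapsto(p,q)$ is a diffeomorphism.

Choose signs so that $e'-e\ll\delta$. The map $z\mapsto(p,(q-p)/\delta)$ has Jacobian $\asymp1$, and depends smoothly on the bounded parameters $e$ and $(e'-e)/\delta$. Therefore
\[
\mathcal K_g=\delta^{-1}\iint D(p)D(q)\,\Psi\Big(p,\frac{q-p}\delta,e,\frac{e'-e}\delta\Big)dp\,dq,
\]
where $\Psi$ has bounded derivatives. As $\int|D|\ll T^\epsilon$, this proves \eqref{kernel}.

Decompose $\mathcal K_g$ dyadically in $\delta$. Cut each piece smoothly into $O(\delta^{-2})$ boxes of side $\asymp\delta$, and expand in Fourier series on each box. Up to a negligible error, each dyadic piece becomes a sum of $O(T^\epsilon\delta^{-2})$ terms $c(g)F\otimes F'$. Here $c(g)\ll T^\epsilon\delta^{-1}$, and $F,F'$ are $\delta$-bumps independent of $g$. Cauchy--Schwarz and Proposition \ref{variance} now give the lemma.
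\end{proof}

\subsection{The main terms}

\begin{lem}\label{main}
For $\nu'\in\{\nu,\nu_0\}$,
\[
\int_X\psi\,(\nu_0\otimes\nu')\big((1-\omega)D(p)D(q)\big)d\mu=2\int_X\psi\,E(z,2)\,d\mu+O(T^{-1/2+\epsilon}).
\]
\end{lem}

\begin{proof}
Let $y_0=T^{-A}$ with $A$ large. Choose a smooth $\theta(y)$, equal to $0$ for $y\le y_0/2$ and to $1$ for $y\ge y_0$, with $(y\partial_y)^j\theta\ll\log T$ and
\[
\int_0^\infty\theta(y)y^{-w}d^\times y=\frac1w+c_T+O(w)\qquad(w\to0).
\]
Apply Mellin inversion and move the contour to $\Re w=-\frac14$. For the test functions occurring here we get, with a negligible error,
\begin{equation}\label{incomplete}
\nu_0(F)=2\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\theta(\Im\gamma z)\,\n(\gamma F)+\frac6{\pi^2}\int F\log(1+p_z^2)\,d\ell .
\end{equation}
We insert this for the first factor of $\nu_0\otimes\nu'$.

The logarithmic term contributes a constant multiple of $\int\psi(gi)\nu'(gF_1)dg$, where, taking $z=i$,
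\[
F_1(\ell')=D(q)\int(1-\omega)D(p)\log(1+p^2)\,d\ell .
\]
Since $\omega$ is $G$-invariant, derivatives in $\ell'$ may be moved from $\omega$ onto $D(p)\log(1+p^2)$. Thus $F_1$ is a combination of $O(1/\rho)$ $\rho$-bumps, with coefficients $O(T^{-1/2+\epsilon})$. For such a bump $F$, unfolding \eqref{incomplete} gives $\int_{\mathrm{ht}\le T^3}|\nu_0(gF)|dg\ll T^\epsilon\rho^2$. By Proposition \ref{variance} and \eqref{M}, the same integral for $\nu_1$ is $O(\rho^{3/2})$. So this term is $O(T^{-1/2})$.

The sum over $\gamma$ unfolds to
\begin{equation}\label{unf}
2\int_0^\infty\theta(y)\int_0^1\psi(x+iy)\,\nu'(n(x)a(y)F_0)\,dx\,\frac{dy}y,
\end{equation}
where
\[
F_0(\ell')=D(p_i(\ell'))\int\big(1-\omega(\{b,\infty\},\ell')\big)D(b)\,db .
\]
As in the proof of Lemma \ref{err}, $\omega=1$ here unless the two geodesics are within $O(\rho)$ of each other. So $F_0$ is $T^{1/2+\epsilon}$ times a $\rho$-bump centred at $\{0,\infty\}$. Two vertical geodesics have $|u|=1$ and $\omega=\frac12$. Hence $\n(F_0)=\frac12$, up to a negligible error.

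The $y$-integral in \eqref{unf} has logarithmic length $O(\log T)$. It therefore suffices to prove, for $y_0/2\le y\le2T^2$, that
\begin{equation}\label{goal}
\int_0^1\psi(x+iy)\big(\nu'(n(x)a(y)F_0)-y\big)dx\ll T^{-1/2+\epsilon}.
\end{equation}
Indeed, the term $y$ folds back to $2\int_X\psi E(z,2)d\mu+O(y_0\log T)$.

\emph{The case $\nu'=\nu_0$.} Use \eqref{incomplete} with $z=x+iy$. The identity coset gives $y$ up to a negligible error, and the logarithmic term is $O(T^{-1})$. A coset with bottom row $(c,d)$, $c\ge1$, gives $O(T^\epsilon\Im\gamma z)$. It gives zero unless $c\le2/y_0$, and either $|x+d/c|\ll\rho y$ or $|x+d/c|\gg y/\rho$. Summing over $d$ and integrating over $x$, we obtain
\[
\ll T^\epsilon\sum_{c\le2/y_0}\frac1c\int_{|x|\ll\rho y\ \text{or}\ |x|\gg y/\rho}\frac{y\,dx}{x^2+y^2}\ll T^\epsilon\rho .
\]

\emph{The case $\nu'=\nu$.} On the support of $\Phi_{F_0}$, the two vectors are proportional, in some order, to $(1,b)$ and $(b',1)$ with $b,b'\ll\rho$. Each derivative of $|1-bb'|^{-2s}$ costs $O(T\rho)$. So, by Fourier series, $\Phi_{F_0}/(\zeta(2s)\zeta(2s-1))$ is up to a negligible error a combination of $O(T^\epsilon)$ products $f_1\otimes f_2$ and $f_2\otimes f_1$, with coefficients $O(T^\epsilon)$. Here
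\[
f_1(1,b)=\phi_1(b/\rho),\qquad f_2(1,b)=|b|^{-2s}\phi_2(1/(\rho b)),
\]
and the $\phi_i$ have bounded support and satisfy $\phi_i^{(j)}\ll T^{j\epsilon}$.

At the frequencies $ny$ which occur, both $\hat f_i$ are $O(T^{-1/2+\epsilon})$, and they decay rapidly beyond $T^{1/2+\epsilon}$. This is clear for $f_1$. For $f_2$, apply the second derivative test where $|b\,ny|\asymp T$, and integrate by parts elsewhere.

By \eqref{fourier}, $Z_s(f_i)(n(x)a(y))$ has constant term $O(T^\epsilon y^{1/2})$. Its other Fourier coefficients are $O(T^{-1/2+\epsilon}y^{1/2})$, and may be restricted to $|n|y\le T^{1/2+\epsilon}$. We multiply out.

By \eqref{cusp}, the products of the constant terms add up to $y$, with a negligible error. By Parseval, the product of the two nonconstant parts has $L^1$-norm $O(T^{-1/2+\epsilon})$ on $[0,1]$. In the cross terms, the smoothness of $\psi$ restricts us to $0<|n|y\le T^\epsilon$, which forces $y\le T^\epsilon$. By Parseval again, they contribute
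\[
\ll T^\epsilon y^{1/2}\Big(\frac1y\cdot\frac yT\Big)^{1/2}\ll T^{-1/2+\epsilon}.
\]
This proves \eqref{goal}.
\end{proof}

We now assemble the pieces. Use Lemma \ref{main}, formula \eqref{nu0D}, and the first part of Lemma \ref{cross} for the admissible function $T^{-3}\psi\cE_T$. They give
\begin{align*}
B(\nu_0,\nu)&=\int_X\psi\big(\cE_T|E|^2-2E(z,2)\big)d\mu+O(T^{-1/2+\epsilon}),\\
B(\nu_0,\nu_0)&=\int_X\psi\big(\cE_T^2-2E(z,2)\big)d\mu+O(T^{-1/2+\epsilon}).
\end{align*}
Since $B(\nu,\nu)=2B(\nu_0,\nu)-B(\nu_0,\nu_0)+B(\nu_1,\nu_1)$, Lemmas \ref{cross} and \ref{err} yield \eqref{precise}. \qed

\section{Proof of Theorem \ref{global}}

Put $l=-\frac{\varphi'}\varphi(s)=4\Re\alpha_1$. For $y\ge T^2$, each Eisenstein series in $H_T$ may be replaced by its constant term, with an exponentially small error. The constant term of $\cE_T$ is $2y+L$, where $L=\frac6\pi(c_0-\log y)+\frac3\pi l$. The nonoscillating part of $H_T$ is thus
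\[
6y^2-12y(2y+L)+3(2y+L)^2+6y^2+6\varphi(2)y^{-1}=3L^2+6\varphi(2)y^{-1}.
\]
The other terms are bounded multiples of $y^{2\pm2iT}$, $y^{2\pm4iT}$ and $Ly^{1\pm2iT}$.

Take $\psi=\chi(y/T^2)$ on the standard fundamental domain. Integrating the oscillating terms by parts, we get $\int^{reg}_X(1-\psi)H_T\,d\mu\ll T^{-1}$. As $\int_X^{reg}E(z,2)d\mu=0$, the bound \eqref{precise} gives
\begin{equation}\label{last}
\int_X^{reg}|E|^4d\mu=3\int_X^{reg}\big(2\cE_T|E|^2-\cE_T^2\big)d\mu+O(T^\epsilon\Delta).
\end{equation}

Write $\varphi(1+\eta)=\sum_{j\ge-1}\varphi_j\eta^j$. Zagier's formula for three Eisenstein series \cite{Za} states that
\[
\int_X^{reg}|E|^2E(z,1+\eta)\,d\mu=\frac{\xi(1+\eta)^2\xi(1+\eta+2iT)\xi(1+\eta-2iT)}{\xi(2+2\eta)\,|\xi(1+2iT)|^2}=:\sum_{j\ge-2}r_j\eta^j .
\]
Below we omit the terms in which the exponent of $A$ is not near $0$. We have
\begin{align*}
\int_{\mathrm{ht}\le A}|E|^2E(z,1+\eta)\,d\mu&=\sum_jr_j\eta^j-2\varphi(1+\eta)\frac{A^{-\eta}}\eta+\cdots,\\
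\int_{\mathrm{ht}\le A}E(z,1+\eta)E(z,1+\eta')\,d\mu&=\frac{\varphi(1+\eta')A^{\eta-\eta'}-\varphi(1+\eta)A^{\eta'-\eta}}{\eta-\eta'}+\cdots.
\end{align*}
Now $\cE_T$ is the coefficient of $\eta^0$ in $(2+l\eta)E(z,1+\eta)$. Extracting coefficients, and then the constant term in $A$, we find
\[
\int_X^{reg}\cE_T|E|^2d\mu=2(r_0-2\varphi_1)+l(r_{-1}-2\varphi_0),\qquad\int_X^{reg}\cE_T^2\,d\mu=l^2\varphi_{-1}-4\varphi_1 .
\]
Since $\xi(2)=\pi/6$, Taylor expansion gives $\varphi_{-1}=\frac3\pi$ and $r_{-1}-2\varphi_0=\frac3\pi l$, and
\begin{align*}
\tfrac\pi6r_0&=\Re\alpha_2+|\alpha_1|^2+4(a_0-\beta_1)\Re\alpha_1+a_0^2+2a_1-4a_0\beta_1+4\beta_1^2-2\beta_2,\\
\tfrac\pi6\varphi_1&=2a_1-2a_0\beta_1+2\beta_1^2-\beta_2 .
\end{align*}
Also $\frac3\pi l^2=\frac{24}\pi(|\alpha_1|^2+\Re(\alpha_1^2))$. So the integral on the right of \eqref{last} equals
\[
4(r_0-\varphi_1)+\tfrac3\pi l^2=\mathcal R(T).
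\]
Together with \eqref{M}, this proves \eqref{e-global}.

For the second assertion, \cite[Proposition 4.2]{DK1} and the estimates following it give
\[
\int_X^{reg}|E|^4d\mu=\mathcal M(T)+\mathcal R(T)+\mathcal C(T)+O(T^{-1/2+\epsilon}).
\]
Here, by Stirling's formula, the continuous spectrum contributes
\[
\mathcal C(T)\ll T^{-1}+T^{-1/2+\epsilon}\int_0^{3T}\frac{|\zeta(\frac12+it)|^4\,|\zeta(\frac12+i(t+2T))\zeta(\frac12+i(t-2T))|^2}{(1+t)(1+|t-2T|)^{1/2}}\,dt .
\]
For $t\le T$, apply Weyl's bound to the two shifted factors and the fourth moment bound to the first. For $t\ge T$, apply Weyl's bound to the first factor, and Cauchy--Schwarz and the fourth moment bound to the other two. Both ranges give $O(T^{-1/3+\epsilon})$. \qed

\section{Proofs of Theorems \ref{local} and \ref{avg}}

Let $\psi$ be admissible. By Lemma \ref{cross}, \eqref{nu0D} and \eqref{loc}, up to a negligible error,
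\[
\int_X\psi(|E|^2-\cE_T)\,d\mu=\int_{\Gamma\backslash G}\nu_1(gF_g)\,dg,\qquad F_g(\ell)=\int\psi_gD(p_z(\ell))\,d\mu .
\]
Derivatives in $\ell$ can be moved onto $\psi_g$, so $F_g$ is $T^\epsilon$ times a $1$-bump. Expanding in Fourier series and using Proposition \ref{variance}, we get
\begin{equation}\label{que}
\int_X\psi(|E|^2-\cE_T)\,d\mu\ll T^{-1/2+\epsilon}M(T^\epsilon)^{1/2}\ll T^{-1/6+\epsilon}.
\end{equation}
This rate for the second moment is due to Young \cite{Yo}.

Now let $\psi$ be as in Theorem \ref{local}. Cutting it off smoothly at height $T^2$ causes a negligible error, and then $\psi$ and $\psi\cE_T/\log T$ are admissible. We have
\begin{equation}\label{split}
|E|^4-3\cE_T^2+6E(z,2)=H_T+6\cE_T(|E|^2-\cE_T).
\end{equation}
So \eqref{e-local} follows from Theorem \ref{wick} and \eqref{que}. Approximating the indicator function of $\Omega$ from above and below by smooth functions gives \eqref{rwc}. This proves Theorem \ref{local}.

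By \eqref{precise}, \eqref{last} and \eqref{que}, each of the three error terms in Theorem \ref{avg} is
\[
\ll T^\epsilon\big(\Delta+T^{-1/2}M(T^\epsilon)^{1/2}\big).
\]
The Lindel\"of Hypothesis gives $M(U)\ll U^2T^\epsilon$ for $U\le T$, which makes this $O(T^{-1/2+\epsilon})$. Unconditionally, the approximate functional equation and the mean value theorem for Dirichlet polynomials give
\[
\int_{T_0}^{2T_0}|L(\half+2iT,\sigma)|^2dT\ll T_0^{1+\epsilon}\qquad(C_\sigma\le T_0).
\]
By \eqref{ls}, the bound $M(U)\ll U^2T_0^\epsilon$ therefore holds on average. Bounding the maximum in $\Delta$ by a sum over dyadic $U$ completes the proof of Theorem \ref{avg}. \qed

\smallskip

\emph{Remark:} Suppose that \eqref{e-local} held with error $O(T^{-\vartheta})$ for some $\frac16<\vartheta<\frac13$, uniformly on bounded sets of test functions. For large $T$ we have $\cE_T\gg y+\log T$ on the fundamental domain, so we could take $\psi=u_j/\cE_T$. Then \eqref{split} and Theorem \ref{wick} would give $\int_Xu_j|E|^2d\mu\ll T^{-\vartheta}$. By \eqref{rs} and Stirling's formula, this means $L(\frac12+2iT,u_j)\ll T^{1/2-\vartheta+\epsilon}$ whenever $L(\frac12,u_j)\ne0$. That is stronger than the Weyl bound.

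\begin{thebibliography}{DK3}

\bibitem[A+]{Ad} A. Adve, J. Bonifacio, P. Kravchuk, D. Maz\'a\v c, S. Pal, A. Radcliffe and G. Rogelberg, \emph{Weyl bound for trilinear periods via conformal bootstrap}, arXiv:2508.20576.

\bibitem[AZ]{AZ} N. Anantharaman and S. Zelditch, \emph{Patterson--Sullivan distributions and quantum ergodicity}, Ann. Henri Poincar\'e 8 (2007).

\bibitem[BR]{BR} J. Bernstein and A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. 172 (2010).

\bibitem[BH]{BH} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. 144 (2008).

\bibitem[BJN]{BJN} V. Blomer, S. Jana and P. D. Nelson, \emph{The Weyl bound for triple product $L$-functions}, Duke Math. J. 172 (2023).

\bibitem[DI]{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).

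\bibitem[DK1]{DK1} G. Djankovi\'c and R. Khan, \emph{A conjecture for the regularized fourth moment of Eisenstein series}, J. Number Theory 182 (2018); arXiv:1708.08210.

\bibitem[DK2]{DK2} G. Djankovi\'c and R. Khan, \emph{On the Random Wave Conjecture for Eisenstein series}, Int. Math. Res. Not. (2020); arXiv:1809.07848.

\bibitem[DK3]{DK3} G. Djankovi\'c and R. Khan, \emph{The fourth moment of truncated Eisenstein series}, arXiv:2408.14815.

\bibitem[HR]{HR} D. Hejhal and B. Rackner, \emph{On the topography of Maass waveforms for $PSL(2,\mathbb Z)$}, Experiment. Math. 1 (1992).

\bibitem[Hu]{Hu} P. Humphries, \emph{Equidistribution in shrinking sets and $L^4$-norm bounds for automorphic forms}, Math. Ann. 371 (2018).

\bibitem[HK]{HK} P. Humphries and R. Khan, \emph{$L^p$-norm bounds for automorphic forms via spectral reciprocity}, arXiv:2208.05613.

\bibitem[JM]{JM} M. Jutila and Y. Motohashi, \emph{Uniform bound for Hecke $L$-functions}, Acta Math. 195 (2005).

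\bibitem[Ki]{Ki} H. Ki, \emph{$L^4$-norms and sign changes of Maass forms}, arXiv:2302.02625.

\bibitem[LS]{LS} W. Luo and P. Sarnak, \emph{Quantum ergodicity of eigenfunctions on $PSL_2(\mathbb Z)\backslash\mathbb H^2$}, Publ. Math. IH\'ES 81 (1995).

\bibitem[MV]{MV} P. Michel and A. Venkatesh, \emph{The subconvexity problem for $GL_2$}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Sp]{Sp} F. Spinu, \emph{The $L^4$ norm of the Eisenstein series}, Ph.D. thesis, Princeton University, 2003.

\bibitem[Yo]{Yo} M. P. Young, \emph{The quantum unique ergodicity conjecture for thin sets}, Adv. Math. 286 (2016).

\bibitem[Za]{Za} D. Zagier, \emph{The Rankin--Selberg method for automorphic functions which are not of rapid decay}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 28 (1981).

\bibitem[Zh]{Zh} T. Zhu, \emph{The random wave conjecture for the fourth moment of Hecke--Maass forms}, arXiv:2612.39693.

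\bibitem[Zy]{Zy} A. Zygmund, \emph{On Fourier coefficients and transforms of functions of two variables}, Studia Math. 50 (1974).

\end{thebibliography}

\end{document}
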